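# The sharp rate of convergence for the space-time discrete KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cannizzaro and Matetski proved that a general family of explicit finite difference schemes converges to the KPZ equation, in probability and up to a stopping time. We determine the speed of this convergence. For initial heights of Hölder regularity above 1/4, the error at positive times is at most $\varepsilon^{1/2-\kappa}$, on any bounded time interval and with overwhelming probability. After division by $\varepsilon^{1/2}$, it converges in law to the linearised equation driven by a new white noise. No method based on cell averages of the noise has a better order. The proof combines a Cole–Hopf transform carrying a local quadratic correction with a replacement estimate that requires no invariant measure.

## 1 Introduction

The KPZ equation models the height $h$ of a randomly growing interface. We write it, together with the stochastic Burgers equation for $u=\partial_xh$, as
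$$\partial_th=\nu\partial_x^2h+(\partial_xh)^2+C_\star\partial_xh+\xi,\qquad \partial_tu=\nu\partial_x^2u+\partial_xu^2+C_\star\partial_xu+\partial_x\xi ,$$
where $\xi$ is a space-time white noise of spatial period one. Since $u$ is only a distribution, its square has to be interpreted. Following Bertini and Giacomin [BG], we set $h=\nu\log Z$, where $Z$ is the Itô solution of
$$\partial_tZ=\nu\partial_x^2Z+C_\star\partial_xZ+\nu^{-1}Z\xi,\qquad Z(0)=e^{h_0/\nu}.\tag{1.1}$$

This transform does not linearise a typical lattice approximation. Such approximations have therefore been studied through energy solutions when the invariant measure is explicit [GJ, JM], and through paracontrolled calculus or regularity structures otherwise [GP, CM, EH, BN]. Cannizzaro and Matetski [CM] treated schemes that are discrete in both variables, and left the rate of convergence open. Our aim is to find it.

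Let $\varepsilon=1/N$ with $N\in\mathbb N$. For finitely supported $p,\varpi:\mathbb Z\to\mathbb R$ and $\mu:\mathbb Z^2\to\mathbb R$, put
$$\Delta_\varepsilon f(x)=\varepsilon^{-2}\sum_yp(y)\big(f(x+\varepsilon y)-f(x)\big),\qquad D_\varepsilon f(x)=\varepsilon^{-1}\sum_y\varpi(y)f(x+\varepsilon y),$$
$$B_\varepsilon(f,g)(x)=\sum_{y,y'}\mu(y,y')f(x+\varepsilon y)g(x+\varepsilon y').$$

**Assumption 1.1.** The function $p$ is even, $\sum p=1$, $\sum y^2p(y)=2\nu>0$, and $\hat p(k)=\sum p(y)e^{iky}$ satisfies $|\hat p(k)|<1$ for $k\notin2\pi\mathbb Z$. Moreover $\sum\varpi=0$, $\sum y\varpi(y)=1$ and $\sum\mu=1$.

Let $\xi^\varepsilon(t,x)$ be the average of $\xi$ over $[t,t+\varepsilon^2)\times I_x$, where $I_x=[x-\frac\varepsilon2,x+\frac\varepsilon2)$. On $\varepsilon^2\mathbb N\times\varepsilon\mathbb Z$ the scheme is
$$\varepsilon^{-2}\big(u^\varepsilon(t+\varepsilon^2)-u^\varepsilon(t)\big)=\Delta_\varepsilon u^\varepsilon+D_\varepsilon B_\varepsilon(u^\varepsilon,u^\varepsilon)+D_\varepsilon\xi^\varepsilon .\tag{1.2}$$
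We can factor $D_\varepsilon=\nabla_\varepsilon A_\varepsilon$, where $\nabla_\varepsilon$ is the forward difference quotient and $A_\varepsilon$ is a finite convolution of total mass one. Then $u^\varepsilon=\nabla_\varepsilon h^\varepsilon$, where
$$\varepsilon^{-2}\big(h^\varepsilon(t+\varepsilon^2)-h^\varepsilon(t)\big)=\Delta_\varepsilon h^\varepsilon+A_\varepsilon B_\varepsilon(\nabla_\varepsilon h^\varepsilon,\nabla_\varepsilon h^\varepsilon)+A_\varepsilon\xi^\varepsilon .\tag{1.3}$$

Fix $\beta\in(0,\frac12)$ and a $\beta$-Hölder function $h_0$ such that $h_0(\cdot+1)-h_0$ is constant. Thus $u_0=h_0'$ is an arbitrary element of $\mathcal C^{\beta-1}(\mathbb T)$. We let $h^\varepsilon(0,x)$ be the average of $h_0$ over $I_x$, and extend $h^\varepsilon$ to be constant on space-time cells.

To describe the error, take a white noise $\tilde\xi$ independent of $\xi$ and define
$$\partial_tV=\nu\partial_x^2V+C_\star\partial_xV+\nu^{-1}V\xi+Z\tilde\xi,\quad V(0)=0,\qquad\Psi=V/Z.\tag{1.4}$$
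This is the Cole–Hopf form of $\partial_t\Psi=\nu\partial_x^2\Psi+(2\partial_xh+C_\star)\partial_x\Psi+\tilde\xi$. We write $|t|_\varepsilon=\sqrt t\vee\varepsilon$, $\varphi_x^\lambda=\lambda^{-1}\varphi((\cdot-x)/\lambda)$ and $\langle f,\varphi\rangle_\varepsilon=\varepsilon\sum_{x\in\varepsilon\mathbb Z}f(x)\varphi(x)$.

**Theorem 1.2.** *Under Assumption 1.1 there are constants $C_\star$, $\sigma\ge(12\nu^3)^{-1/2}$ and $c_\varepsilon=O(\varepsilon^{-1})$, depending only on the scheme, with the following properties. Put $e^\varepsilon=h^\varepsilon-c_\varepsilon t-h$ and $\gamma=\frac12\wedge2\beta$.*

**(i) Rate.** *Let $T,M,\kappa,m>0$ and $\alpha\in[-1,-\frac12)$. With probability $1-O(\varepsilon^m)$, uniformly over $\|h_0\|_{\mathcal C^\beta([0,1])}\le M$,*
$$|e^\varepsilon(t,x)|\le\varepsilon^{-\kappa}\big(\varepsilon^\gamma+\varepsilon|t|_\varepsilon^{\beta-1}\big),\tag{1.5}$$
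$$|\langle u^\varepsilon(t),\varphi_x^\lambda\rangle_\varepsilon-\langle u(t),\varphi_x^\lambda\rangle|\le\varepsilon^{\gamma|2\alpha+1|-\kappa}\,\lambda^\alpha\,|t|_\varepsilon^{\beta-1}\tag{1.6}$$
*for all $t\le T$, $x\in\mathbb R$, $\lambda\in[\varepsilon,1]$, and all $\varphi$ supported in $[-1,1]$ with $\|\varphi\|_{\mathcal C^1}\le1$.*

**(ii) Law of the error.** *If $\beta>\frac14$, then for all $t,\kappa>0$ the pair $(h(t),\varepsilon^{-1/2}e^\varepsilon(t))$ converges in law to $(h(t),\sigma\Psi(t))$ in $\mathcal C([0,1])\times\mathcal C^{-\kappa}(\mathbb T)$.*

**(iii) Optimality.** *Let $\beta>\frac14$, $t>0$ and $0\ne\varphi\in\mathcal C^\infty(\mathbb T)$. Let $\mathcal A_\varepsilon$ be any random variables measurable with respect to $\mathcal G_\varepsilon=\sigma\{\xi([0,s]\times I_x):s\ge0,\ x\in\varepsilon\mathbb Z\}$. Then*
$$\lim_{r\to0}\limsup_{\varepsilon\to0}\mathbb P\Big(\Big|\mathcal A_\varepsilon-\int_0^1h(t,x)\varphi(x)\,dx\Big|\le r\varepsilon^{1/2}\Big)=0 .$$

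The bound (1.6) is a rate in the distance used in [CM]. By Borel–Cantelli, the convergence in (i) is almost sure. Taking $\varphi$ to be a derivative in (iii) gives the lower bound for $u$. We do not claim sharpness when $\beta\le\frac14$, and we do not estimate the scheme on the exceptional event.

**Remark 1.3.** The schemes of [CM], including Zabusky's, satisfy Assumption 1.1 with $\hat p\ge\frac12$. We have made the diffusivity and the normalisation $\sum\mu=1$ explicit, and translated the noise by half a time step. The initial data of [CM] are covered by the uniformity in (i). Indeed, grid functions bounded in the discrete $\mathcal C^\beta$ norm are cell averages of functions bounded in $\mathcal C^\beta$: interpolate linearly and add a bump of height $O(\varepsilon^\beta)$ in each cell. Random data independent of $\xi$ are handled by conditioning.

The proof rests on three points.

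- The gradient of the height at the lattice scale has size $\delta\asymp\varepsilon^{1/2}$, and there are about $\delta^{-4}$ time steps. To see an error of size $\delta$, we must identify the drift in one step up to $o(\delta^5)$.
- The quadratic defect of the Cole–Hopf transform becomes a discrete gradient after a change of variables with exponentially decaying coefficients.
- The remaining terms are averaged by following Wick polynomials backwards along the heat flow. Three rounds of this argument give the required precision.

The closest earlier result is that of Gerencsér, Hsu and Steele [GHS]. Using regularity structures, they obtain the sharp rate $1/2$ and a limit like (1.4) for the continuum equation with mollified noise, for any positive Hölder regularity of the data. They leave discrete approximations to future work. The form of (ii) is thus due to them, although our proof is different. Davie and Gaines [DG] found the order barrier for the multiplicative heat equation, and Hairer and Matetski [HM] obtained rate $\frac12-\kappa$ for Burgers-type equations whose noise is one derivative smoother than here.

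Approximate Cole–Hopf transforms were used to prove convergence in law in [DT, AC, Y]. Our change of variables is a normal form in the sense of Shatah [Sh], and Proposition 3.3 plays the role of the Boltzmann–Gibbs principle of [GJ]. We also borrow the dyadic martingale decomposition of stochastic sewing [L], the martingale approach to error distributions [KP], and the coupling method for lower bounds [MY].

**Plan of the paper.** Section 2 collects standard tools. Section 3 constructs the transform and states two local estimates, which are proved in Section 4. Section 5 extends the bounds to macroscopic times. Theorem 1.2 is proved in Section 6.

### Spaces and conventions

Unless stated otherwise we use lattice units: the mesh and the time step are one, and the period is $N$. The noise is rescaled to be a standard white noise in these units. We write $\nabla f=f(\cdot+1)-f$, $Pf=\sum p(y)f(\cdot+y)$ and $L_s=\sqrt{1+s}$. The operators $A,B$ are $A_\varepsilon,B_\varepsilon$ with $\varepsilon=1$.

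For $f$ with periodic gradient, let $[f]=\sup_{0<|x-y|\le N}|f(x)-f(y)|/|x-y|^{1/2}$. For $1\le L\lesssim N$ and all $x,y$,
$$|f(x)-f(y)|\lesssim[f]\,L^{1/2}(1+|x-y|/L).\tag{1.7}$$
For $\phi:\mathbb Z\to\mathbb R$, $|\phi|_1$ is the $\ell^1$ norm, and $|\phi|_2$ is the $\ell^2(\mathbb Z/N\mathbb Z)$ norm of the periodisation of $|\phi|$.

The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, with $q\ge2$ arbitrary. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\varepsilon^m)$ for every $m$. This property is preserved under polynomially many intersections. Implicit constants may depend on the scheme and on $\beta,M,T,q,\kappa$, and $N$ is always large. Constants $C$ in exponents do not depend on $\kappa$.

## 2 Elements of heat kernel and Gaussian analysis

The two lemmas of Section 2.1 are standard. Their proofs are recalled in the appendix.

### 2.1 Heat kernels and the stochastic heat equation

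**Lemma 2.1.** *Let $\tilde p=p+\varepsilon p'$, where $p'$ is bounded, is supported in a fixed finite set, and has sum zero. Let $\tilde p_s$ be its $s$-th convolution power. For fixed $\lambda>0$ and $k\in\mathbb N$, and for $s\lesssim N^2$,*
$$|\nabla^k\tilde p_s(y)|\lesssim L_s^{-1-k}e^{-\lambda|y|/L_s}.$$
*If $\sum yp'(y)=C_\star+O(\varepsilon)$ and $G_s$ is the Gaussian density with mean $\varepsilon C_\star s$ and variance $2\nu s$, then $|\tilde p_s(y)-G_s(y)|\lesssim L_s^{-2}e^{-\lambda|y|/L_s}$ for $s\ge1$.*

In particular $|\nabla^k\tilde p_s|_1\lesssim L_s^{-k}$ and $|\nabla^k\tilde p_s|_2\lesssim L_s^{-k-1/2}$, also with weights $e^{\lambda|y|/L_s}$. Taking the difference of two translates at distance $r$ gains a factor $1\wedge(r/L_s)$.

**Lemma 2.2.** *In macroscopic units, the suprema of $Z$ and $1/Z$ on compact sets have all moments. Locally uniformly,*
$$\|Z(t,x)-Z(s,y)\|_q\lesssim(|t-s|^{1/2}+|x-y|)^\beta,\qquad\|Z(t,x)-Z(t,y)\|_q\lesssim t^{\frac\beta2-\frac14}|x-y|^{1/2}.$$
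*These bounds are uniform over $\|h_0\|_{\mathcal C^\beta([0,1])}\le M$.*

### 2.2 Local polynomials and Wick ordering

Let $\eta_n(x)=\xi([n,n+1)\times[x-\frac12,x+\frac12))$. These are standard Gaussians, independent up to periodicity. Set
$$\zeta_n=A\eta_n,\qquad\delta=\varepsilon^{1/2}/\nu,$$
and let $\mathcal F_n$ be generated by the noise before time $n$.

We use polynomials in the variables $w(y)$ and $\delta\eta(y)$, $y\in\mathbb Z$, which have *order* one, and $\delta^2$, which has order two. "Of order $k$" means homogeneous of that order. The *mass* $\|\Phi\|$ of a polynomial is the sum of the absolute values of its coefficients.

A polynomial is *local* if its coefficients decay exponentially in the largest $|y|$ involved. By translation it defines a function $\Phi(x)$ on $\mathbb Z$. Local polynomials are stable under products, substitution and expectation in $\eta$.

Suppose $\Phi$ is local, has order $k$ and has mean zero in $\eta$. If $w$ is deterministic and $\delta,\|w\|_\infty\lesssim d$, then
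$$\Big\|\sum_y\phi(y)\Phi(y)\Big\|_q\lesssim\delta d^{k-1}|\phi|_2 .\tag{2.1}$$
To see this, centre each monomial. Those containing no $\eta$ disappear. Each of the others is independent of all but boundedly many of its translates modulo $N$. This gives the case $q=2$, and hypercontractivity gives the rest.

The function $1-\hat p^2$ vanishes only on $2\pi\mathbb Z$, to second order. Hence $|e^{ik}-1|^2|\hat A(k)|^2/(1-\hat p(k)^2)$ is the Fourier transform of an exponentially decaying sequence $\mathsf C$. Let $\mathsf C_s$ be the periodisation of $P^{2s}\mathsf C$. For $s\le N^2$,
$$\|\mathsf C_s\|_\infty\lesssim L_s^{-1},\qquad\sum_{y\bmod N}|\mathsf C_s(y)|\lesssim1,\qquad\mathsf C_{s-1}-\mathsf C_s=\operatorname{Cov}(\nabla P^{s-1}\zeta).\tag{2.2}$$
Given sites $y_1,\dots,y_k$, define the Wick monomial
$$\mathcal W_s(U)=\exp\Big(-\frac{\delta^2}2\sum_{i,j}\mathsf C_s(y_i-y_j)\partial_{U_i}\partial_{U_j}\Big)U_1\cdots U_k .$$
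When its argument is a function on $\mathbb Z$, we evaluate that function at $y_1,\dots,y_k$. By (2.2),
$$\mathbb E\,\mathcal W_{s-1}(U+\delta\nabla P^{s-1}\zeta)=\mathcal W_s(U).\tag{2.3}$$

For a polynomial in $(w,\delta^2)$, let $\langle\Phi\rangle=\mathbb E\Phi(\delta X)$, where $X$ is a centred Gaussian field with covariance $\mathsf C_0$. This vanishes in odd order. If $\Phi$ has order $k$, then $\Phi-\langle\Phi\rangle$ is a combination of terms $\delta^{2i}\mathcal W_0(w)$ with $\mathcal W_0$ of degree $k-2i\ge1$. The absolute values of the coefficients sum to $O(\|\Phi\|)$.

## 3 Analysis of the discrete equation

In this section we turn the scheme into a perturbed heat equation and state the estimates that control the perturbation. With $H_n(x)=\nu^{-1}h^\varepsilon(\varepsilon^2n,\varepsilon x)$ and $Q(w)=\nu AB(w,w)$, equation (1.3) becomes
$$H_{n+1}=PH_n+Q(\nabla H_n)+\delta\zeta_n .\tag{3.1}$$

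### 3.1 The corrected Cole–Hopf transform

Below, subscripts on polynomials indicate their order.

**Proposition 3.1.** *There are constants $c_1,v$ and a local quadratic form $W$, all independent of $N$, such that*
$$g_n=H_n+W(\nabla H_n)-c_1\delta^2n,\qquad w_n=\nabla g_n,\qquad Y_n=e^{g_n}$$
*satisfy*
$$Y_{n+1}=PY_n+Y_n\mathfrak m+\nabla\big(Y_n(v\delta^2+F)\big)+Y_nR+Y_n\mathfrak r_n .\tag{3.2}$$
*The terms have the following properties.*

- *$\mathfrak m=\delta\zeta_n+\mathfrak m_2+\dots+\mathfrak m_5$ is a local polynomial in $(w_n,\delta\eta_n,\delta^2)$, and each summand has mean zero in $\eta_n$.*
- *$F=F_2+F_3$ and $R=R_3+R_4+R_5$ are local polynomials in $(w_n,\delta^2)$. The terms $F_2$ and $R_3$ are combinations of Wick monomials $\mathcal W_0$ of degrees two and three respectively.*
- *$\|\mathfrak r_n\|_\infty\lesssim d^6$ whenever $\delta,\ \|\nabla H_n\|_\infty,\ \delta\|\eta_n\|_\infty\lesssim d$ and $d$ is small.*

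*Proof.* We compute expectations and Wick orderings on $\mathbb Z$. Passing to their periodic versions changes coefficients by amounts exponentially small in $N$, and we put these changes in $\mathfrak r_n$.

Let $W$ be any local quadratic form. Iterating $\nabla H=w-\nabla W(\nabla H)$ expresses $\nabla H$ as a local polynomial in $w$, up to $O(d^6)$. Taylor expansion then gives
$$(Y_{n+1}-PY_n)/Y_n=\delta\zeta+\Xi_2+\dots+\Xi_5+O(d^6)$$
with local $\Xi_k$, where
$$\Xi_2=\tfrac12\big((P-1)g+\delta\zeta\big)^2-\tfrac12\sum_yp(y)\big(g(\cdot+y)-g\big)^2+Q(w)+W(Pw+\delta\nabla\zeta)-PW(w)-c_1\delta^2 .$$
Set $\mathfrak m_k=\Xi_k-\mathbb E_\eta\Xi_k$ and $c_1=\mathbb E[\frac12\zeta^2+W(\nabla\zeta)]$. Then
$$\mathbb E_\eta\Xi_2=Q(w)-Q_0(w)+W(Pw)-PW(w),$$
where $Q_0=\frac12\sum p(y)(g(\cdot+y)-g)^2-\frac12((P-1)g)^2$.

To a quadratic form $\sum f(y,y')w(y)w(y')$ we attach the symbol $\sum f(y,y')\cos k(y-y')$. The monomial $w(y)w(y')$ differs from $w(0)w(|y-y'|)$ by a telescoping sum of translates. A local quadratic form with zero symbol is therefore the gradient of a local quadratic form.

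The symbol of $\mathbb E_\eta\Xi_2$ is $\hat Q-\hat Q_0-(1-\hat p^2)\hat W$. Both $\hat Q$ and $\hat Q_0$ are even trigonometric polynomials equal to $\nu$ at zero. Thus
$$\hat W=\frac{\hat Q-\hat Q_0}{1-\hat p^2}$$
is even and analytic. Its Fourier coefficients $f(y)$ define a local form $W=\sum f(y)w(0)w(y)$. With this choice $\mathbb E_\eta\Xi_2=\nabla F_2$. We may Wick order $F_2$, since constants have zero gradient.

For any $\Phi$ we have
$$Y\nabla\Phi=\nabla(Y\Phi)-Y(e^w-1)\Phi(\cdot+1).\tag{3.3}$$
Apply this to $F_2$ and collect the remaining drift of order three. It has the form $R_3+\delta^2\sum l(y)w(y)$, with $R_3$ Wick cubic. Write $\delta^2\sum l(y)w(y)=v\delta^2w(0)+\nabla F_3$, where $v=\sum l$. Finally use (3.3) for $F_3$, together with $Yw=\nabla Y-Y(e^w-1-w)$. All terms left over have order at least four, and they define $R_4$, $R_5$ and $\mathfrak r_n$. ∎

The transport coefficient in Theorem 1.2 is $C_\star=v/\nu^2$.

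### 3.2 The local estimates

Fix a small $\kappa>0$. In the next two propositions,
$$\varepsilon^{-\kappa}\delta\le d\le\varepsilon^\kappa,\qquad S_d=\lfloor d^{-14/5}\rfloor,$$
and $H_0$ is any deterministic function with periodic gradient and $[H_0]\le d$. All bounds are uniform in $d$ and $H_0$. For $n\le S_d$ we have $L_n\lesssim d^{-7/5}\ll N$ and $dL_n^{1/2}\lesssim d^{3/10}$.

**Proposition 3.2.** *There is a constant $K$ such that, w.o.p.,*
$$[H_n]\le Kd,\qquad\|g_n-g_0\|_\infty\le1\qquad(n\le S_d).\tag{3.4}$$
*For each $n\le S_d$ and each deterministic finitely supported $\phi$, w.o.p.,*
$$\Big|\sum_y\phi(y)\big(Y_nR_3(w_n)\big)(y)\Big|\lesssim d^3\Big(|\phi Y_0|_2+(L_n^{-1/2}+d^{1/5})|\phi Y_0|_1\Big).\tag{3.5}$$

Let $\mathbf E$ denote expectation restricted to the event (3.4).

**Proposition 3.3.** *There are $\theta\in(0,\frac1{15}]$ and $c=c(N)=O(\delta^4\log N)$, independent of $\kappa$, $d$ and $H_0$, such that for $n\le S_d$,*
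$$|\mathbf E\,Y_nF(w_n)|\lesssim Y_0\,(d^2L_n^{-1}+d^{3+\theta}),\qquad|\mathbf E\,Y_n(R(w_n)-c)|\lesssim Y_0\,(d^3L_n^{-3/2}+d^{5+\theta}).$$

At $n=S_d$ we have $d^3L_n^{-3/2}\asymp d^{5+1/10}$. The time window is therefore long enough to go beyond order five.

## 4 Estimates on mesoscopic time intervals

### 4.1 A priori bounds: proof of Proposition 3.2

Put $X_n^{(r)}=\sum_{i<r}\nabla P^i\zeta_{n-1-i}$, which has covariance $\mathsf C_0-\mathsf C_r$. Suppose $[H_j]\lesssim d$ for $n-r\le j\le n$. Duhamel's formula for (3.1), Lemma 2.1 and (1.7) give the deterministic bound
$$\|w_n-\delta X_n^{(r)}\|_\infty\lesssim dL_r^{-1/2}+d^2L_r .\tag{4.1}$$

W.o.p. we have $\delta\|\eta_j\|_\infty\le d$ for all $j\le S_d$. Let $\varsigma$ be the first time at which (3.4) fails. In this proof implicit constants may depend on $K$, but the constants denoted $C_0$ do not.

*Step 1: (3.5) holds w.o.p. on $\{n<\varsigma\}$.* Take $r=n\wedge\lfloor d^{-4/5}\rfloor$. One step changes $g$ by $O(d)$, so $Y_n=Y_{n-r}(1+O(d^{1/5}))$. By (4.1), replacing $Y_nR_3(w_n)$ by $Y_{n-r}R_3(\delta X_n^{(r)})$ produces the second term in (3.5).

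The field $R_3(\delta X_n^{(r)})$ is independent of $\mathcal F_{n-r}$ and is odd in $X_n^{(r)}$, hence centred. In Wick's formula for its covariance, each pairing contains a link between the two factors. By (2.2), this covariance has $\ell^1$ norm $O(\delta^6)$ over a period. On $\{n-r<\varsigma\}$ the new sum therefore has conditional $L^q$ norm $O(\delta^3|\phi Y_0|_2)$. As $\delta\le\varepsilon^\kappa d$, Markov's inequality completes the step.

*Step 2: $\varsigma>S_d$ w.o.p.* Let $\ell=L_{S_d}$. By (1.7), $Y_j(y)\lesssim Y_0(x)e^{|x-y|/\ell}$ for $j<\varsigma$. Take $n\le\varsigma\wedge S_d$ and $r=|x-x'|\le\ell$, and apply Duhamel's formula to (3.2). The contributions to $|Y_n(x)-Y_n(x')|/Y_0(x)$ are as follows.

- The initial condition gives at most $C_0dr^{1/2}$.
- By (2.1) and Burkholder's inequality, the martingale stopped at $\varsigma$ has $L^q$ norm
$$\lesssim\delta\Big(\sum_sL_s^{-1}(1\wedge r/L_s)^2\Big)^{1/2}\lesssim\delta r^{1/2}.$$
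- The gradient term gives $O\big(d^2r^{1/2}\sum_{s<n}L_s^{-3/2}\big)=O(d^2\ell^{1/2}r^{1/2})$.
- By Step 1, the terms $R$ and $\mathfrak r$ give, up to a constant,
$$r^{1/2}d^3\sum_{s<n}L_s^{-1/2}\big(L_s^{-1/2}+L_{n-s}^{-1/2}+d^{1/5}\big)\lesssim r^{1/2}(d^3\ell+d^{16/5}\ell^{3/2})\lesssim r^{1/2}d^{11/10}.$$

The last three contributions are $o(dr^{1/2})$ w.o.p. The same estimates with $\ell$ in place of $r$ bound $|Y_n(x)-Y_0(x)|/Y_0(x)$. Hence $\|g_n-g_0\|_\infty\le C_0d\ell^{1/2}=o(1)$.

Using this last bound for distances above $\ell$, we obtain $[g_n]\le C_0d$. One step of (3.1) gives $\|\nabla H_n\|_\infty\lesssim d$, so $[H_n]\le C_0d+O(d^2)$. With $K=2C_0$, the case $n=\varsigma$ is excluded. ∎

### 4.2 One step of the backward flow

Fix $n\le S_d$, a degree $1\le k\le5$, and arbitrary sites $x,y_1,\dots,y_k$. Define
$$\mathcal Y_s=P^sY_{n-s},\qquad J_s=\mathcal Y_s(x)\,\mathcal W_s(\nabla\log\mathcal Y_s).$$
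On the event (3.4) we have $\mathcal Y_s=Y_{n-s}(1+O(dL_s^{1/2}))>0$. Moreover,
$$J_0=Y_n(x)\mathcal W_0(w_n),\qquad|J_s|\lesssim Y_0(x)\,d^kL_s^{-k/2}.\tag{4.2}$$

**Lemma 4.1.** *For $1\le s\le N^2$ there are polynomials $\Pi_s,\Pi_s'$ in $(w,\delta^2)$, of orders $k+1$ and $k+2$. They do not depend on $n,d,H_0$, are covariant under translation of the sites, and satisfy*
$$\|\Pi_s\|\lesssim L_s^{-2},\qquad|\langle\Pi_s\rangle|\lesssim d^{k+1}L_s^{-(k+3)/2},\qquad\|\Pi_s'\|\lesssim L_s^C .\tag{4.3}$$
*For $1\le s\le n/2$, the quantity $e_s=\mathbf E[J_{s-1}-J_s-\mathcal Y_s(x)\Pi_s(w_{n-s})]$ satisfies*
$$|e_s|\lesssim Y_0(x)\,d^{k+2}L_s^{-(k+1)/2}(L_s^{-1/2}+d^{1/5}),\tag{4.4}$$
$$\big|e_s-\mathbf E[\mathcal Y_s(x)\Pi_s'(w_{n-s})]\big|\lesssim Y_0(x)\,d^{k+3}L_s^C .\tag{4.5}$$
*All constants are uniform in the sites.*

*Proof.* Write $j=n-s$, $L=L_s$, and
$$a=dL^{-1/2},\qquad\rho=dL^{1/2}=aL,\qquad b=d^3(L^{-1/2}+d^{1/5}).$$
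Note that $a^2\rho\le b\lesssim a\rho^2$ and $\rho=o(1)$. We drop the time index $j$.

Condition on $\mathcal F_j$. We may assume that (3.4) holds up to time $j$, and that (3.5) holds at time $j$ for the translates of $p_{s-1}$ and $\nabla p_{s-1}$. We perform Taylor expansions on $\{\delta\|\eta_j\|_\infty\le d\}$, and remove this restriction when integrating polynomials in $\eta_j$. Each change of event costs $O(\varepsilon^m)Y_0(x)$ for every $m$. Below, $\mathbb E_j$ integrates over $\eta_j$, and sizes of random quantities are measured in the conditional $L^q$ norms.

Set
$$\Gamma=\frac{P^{s-1}(Y_{j+1}-PY_j)}{P^sY_j},\qquad\Lambda=\log(1+\Gamma),\qquad U=\nabla\log P^sY_j .$$
Then $\|\Gamma\|_\infty\lesssim d$ pathwise, and
$$J_{s-1}=\mathcal Y_s(x)\,(1+\Gamma(x))\,\mathcal W_{s-1}(U+\nabla\Lambda).\tag{4.6}$$

*Step 1: expansion at one site.* These quantities do not change when a constant is added to $g$. To expand them at a site $z$, we may therefore assume $g(z)=0$.

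Write $f=O_*(r)$ if $|f(z)|+L|\nabla f(z)|$ has size $O(r)$. This norm on functions on $\{z,z+1\}$ is submultiplicative up to a constant. By (1.7) and Lemma 2.1,
$$P^sg=O_*(\rho),\qquad P^sY=1+P^sg+O_*(\rho^2).$$
In particular $P^sw=O(a)$ and $U=P^sw+O(a\rho)$.

We now apply $P^{s-1}$ to the terms of (3.2). By (2.1), the martingale term is a sum of three centred terms,
$$P^{s-1}(Y\mathfrak m)=\delta P^{s-1}\zeta+P^{s-1}(\delta g\zeta+\mathfrak m_2)+O_*(a\rho^2),$$
of which the first two are $O_*(a)$ and $O_*(a\rho)$. The gradient term equals $\nabla P^{s-1}F_2+O_*(a^2\rho)$, and $\nabla P^{s-1}F_2=O_*(a^2)$. Since $j\ge s$, (3.5) gives $P^{s-1}(YR+Y\mathfrak r)=O_*(b)$.

Divide by $P^sY$. We obtain $\Gamma=\Gamma_1+\Gamma_2+\Gamma_3$ and $\Lambda=\Gamma_1+\Lambda_2+\Lambda_3$, where
$$\Gamma_1=\delta P^{s-1}\zeta,\qquad\Gamma_2=P^{s-1}(\delta g\zeta+\mathfrak m_2+\nabla F_2)-\Gamma_1P^sg,\qquad\Lambda_2=\Gamma_2-\tfrac12\Gamma_1^2,$$
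and $\Lambda_3=\Gamma_3+O_*(a^2\rho)$. Their $O_*$ bounds are:

| term | size | conditional mean |
|---|---|---|
| $\Gamma_1$ | $a$ | $0$ |
| $\Gamma_2,\Lambda_2$ | $a\rho$ | $a^2$ |
| $\Gamma_3,\Lambda_3$ | $a\rho^2$ | $b$ |

*Step 2: proof of (4.4).* Write $\mathcal W=\mathcal W_{s-1}$ and $\tilde U=U+\nabla\Gamma_1$, so that $\tilde U-U=O(a/L)$. By (2.2), the $i$-th derivatives of $\mathcal W$ at arguments of size $a$ are $O(a^{k-i})$. The table and the identity $\rho/L=a$ give
$$\begin{aligned}(1+\Gamma(x))\mathcal W(U+\nabla\Lambda)={}&\mathcal W(\tilde U)+\big[\Gamma_1(x)\mathcal W(\tilde U)+\mathcal W'(\tilde U)\cdot\nabla\Lambda_2\big]\\&+(\Gamma_2+\Gamma_3)(x)\,\mathcal W(U)+\mathcal W'(U)\cdot\nabla\Lambda_3+O(a^{k+2}).\end{aligned}$$
The first term has mean $\mathcal W_s(U)$, by (2.3). The second line has mean $O(a^kb/\rho)$. The bracket has mean
$$\mathbb E_j\Big[\Gamma_1(x)\big(\mathcal W(\tilde U)-\mathcal W(U)\big)+\big(\mathcal W'(\tilde U)-\mathcal W'(U)\big)\cdot\nabla\Lambda_2\Big]+\mathcal W'(U)\cdot\nabla^2P^{s-1}F_2 ,\tag{4.7}$$
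where we used that $\mathbb E_j\Gamma_1^2$ is constant in space.

Each term of (4.7) is $O(a^{k+1}/L)$. Define $\Pi_s$ to be (4.7) with $U$ replaced by $P^sw$. This replacement costs $O(\rho a^{k+1}/L)=O(a^{k+2})$. The total error is $O(a^kb/\rho)$, which is (4.4).

*Step 3: bounds on $\Pi_s$.* The bound $|\Pi_s(\nabla g)|\lesssim a^{k+1}/L$ involves only polynomials. It holds for $s\le N^2$ whenever $[g]\vee\delta\lesssim d$, with no smallness assumption. By (2.2), a primitive of $X$ has seminorm $O(\sqrt{\log N})$ in every $L^q$. Since $\delta\sqrt{\log N}\lesssim d$, the bound on $\langle\Pi_s\rangle$ follows.

To bound the mass, regard each factor in (4.7) as a polynomial in $(w,\delta)$ with random coefficients, and sum the $L^q$ norms of these coefficients. In this sense, $P^sw$ and the coefficients of $\mathcal W$ have mass $O(1)$. The factors $P^sg$, $\Gamma_1$, $\nabla\Gamma_1$ and $\nabla^2P^{s-1}F_2$ have masses $O(L)$, $O(L^{-1/2})$, $O(L^{-3/2})$ and $O(L^{-2})$ respectively.

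In $\nabla P^{s-1}(g\zeta)(z)$, the coefficient of $w(y)$ is a sum of $\nabla p_{s-1}$ against $\zeta$ over the half-line beyond $y$. Its norm is $O(L^{-3/2}e^{-|y-z|/L})$. Also, $\nabla P^{s-1}\mathfrak m_2$ has mass $O(L^{-1})$. Thus $\nabla\Lambda_2$ has mass $O(L^{-1/2})$. Both differences in (4.7) contain a factor $\nabla\Gamma_1$, so $\|\Pi_s\|\lesssim L^{-2}$.

*Step 4: proof of (4.5).* Continue the expansion of Step 1 by one order, using only absolute values. Each of $\Gamma(x)$, $U(y_i)$ and $\nabla\Lambda(y_i)$ is a sum of polynomials of orders one to three in $(w,\delta\eta,\delta^2)$, with masses $O(L^C)$, plus a remainder $O(d^4L^C)$.

Substitute these into (4.6). We find that $\mathbb E_j(J_{s-1}-J_s)/\mathcal Y_s(x)$ is a sum of polynomials of orders $k$, $k+1$ and $k+2$, with masses $O(L^C)$, plus $O(d^{k+3}L^C)$. Because (2.3) holds identically in $U$, the first two polynomials are $0$ and $\Pi_s$. We call the third $\Pi_s'$. ∎

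### 4.3 The replacement argument: proof of Proposition 3.3

We omit the factor $Y_0(x)$ from all upper bounds. Telescoping and (4.2) give
$$\mathbf E[Y_n(x)\mathcal W_0(w_n)]=O(d^kL_n^{-k/2})+\sum_{1\le s\le n/2}\Big(\mathbf E[\mathcal Y_s(x)\Pi_s(w_{n-s})]+e_s\Big).\tag{4.8}$$

*First round.* By (4.3) and (4.4), the sum is $O(d^{k+1}\log N+d^{k+2}L_n)=O(d^{k+1/2})$. Expanding in Wick monomials, we conclude that every polynomial $\Phi$ in $(w,\delta^2)$ of order $k\le5$ satisfies
$$|\mathbf E[Y_n(x)(\Phi(w_n)-\langle\Phi\rangle)]|\lesssim\|\Phi\|\,d^k(L_n^{-1/2}+d^{1/2}).\tag{4.9}$$
The site $x$ is arbitrary, so we may average it against $p_s$. For $s\le n/2$, the same bound therefore holds with $\mathcal Y_s(x)$ and $w_{n-s}$ in place of $Y_n(x)$ and $w_n$. This observation also applies to (4.10) below.

*Second round.* Let $k\in\{2,4\}$. Then $\Pi_s$ has odd order, so $\langle\Pi_s\rangle=0$. Applying (4.9) to $\Pi_s$, we bound the sum in (4.8) by a multiple of
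$$d^{k+1}(L_n^{-1/2}+d^{1/2})\log N+d^{k+2}L_n^{1/2}\lesssim d^k(L_n^{-1}+d^{5/4}).$$
Hence every $\Phi$ of order $k\in\{2,4\}$ satisfies
$$|\mathbf E[Y_n(x)(\Phi(w_n)-\langle\Phi\rangle)]|\lesssim\|\Phi\|\,d^k(L_n^{-1}+d^{5/4}).\tag{4.10}$$
As $dL_n^{1/2}\lesssim1$, (4.9) and (4.10) give the required estimates for $F_2$, $F_3$, $R_4-\langle R_4\rangle$ and $R_5$.

*Third round.* It remains to treat a Wick monomial of degree three. Let $\bar c=\sum_{s=1}^{N^2}\langle\Pi_s\rangle$. The mass bound in (4.3) shows that $\bar c=O(\delta^4\log N)$.

We make three replacements in (4.8).

1. By (4.10), replacing each $\Pi_s$ by $\langle\Pi_s\rangle$ costs $O(d^4(L_n^{-1}+d^{5/4})\log N)$.
2. Duhamel's formula gives $\mathbf E[\mathcal Y_s(x)-Y_n(x)]=O(d^2L_s+d^3L_s^2)$. Since $|\langle\Pi_s\rangle|\lesssim d^4L_s^{-3}$, replacing $\mathcal Y_s$ by $Y_n$ costs $O(d^6\log N+d^7L_n)$.
3. Extending the sum of the constants to $s\le N^2$ costs $O(d^4L_n^{-1})$.

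Each cost is $O(d^3L_n^{-3/2}+d^{5+1/5})$.

To sum the $e_s$, define $L_*$ by $L_*^{C+2}=d^{-1/4}$, with $C$ as in Lemma 4.1. For $L_s>L_*$, (4.4) gives a total of $O(d^5(L_*^{-1/2}+d^{1/5}\log N))$. For $L_s\le L_*$, we use (4.5) and apply (4.9) to the odd polynomial $\Pi_s'$. This gives, up to a constant,
$$L_*^{C+2}d^5(L_n^{-1/2}+d^{1/2})\lesssim d^3L_n^{-3/2}+d^{5+1/4}.$$

With $\theta=\frac1{15}\wedge\frac1{8(C+2)}$, we have shown
$$|\mathbf E[Y_n(x)(\mathcal W_0(w_n)-\bar c)]|\lesssim d^3L_n^{-3/2}+d^{5+\theta}.$$
Sum over the Wick monomials of $R_3$. The constant $c$ is the corresponding combination of the $\bar c$, plus $\langle R_4\rangle$. ∎

## 5 Uniform bounds on macroscopic time intervals

We now add up the local estimates and identify the martingale term. Set
$$\tilde Y_n=(1+c)^{-n}Y_n,\qquad\tilde P=\frac{P+v\delta^2\nabla+c}{1+c},\qquad c_\varepsilon=\nu\varepsilon^{-2}\big(c_1\delta^2+\log(1+c)\big).$$
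Lemma 2.1 applies to $\tilde P$. At grid points,
$$\log\tilde Y_n=\nu^{-1}(h^\varepsilon-c_\varepsilon t)+W(\nabla H_n).\tag{5.1}$$
By (3.2), $\tilde Y_n=\tilde P^nY_0+\mathcal M_n+\mathcal R_n$, where
$$\mathcal M_n=\sum_{j<n}\frac{\tilde P^{n-1-j}(\tilde Y_j\mathfrak m)}{1+c},\qquad\mathcal R_n=\sum_{j<n}\frac{\tilde P^{n-1-j}\big(\nabla(\tilde Y_jF)+\tilde Y_j(R-c+\mathfrak r_j)\big)}{1+c}.$$

A shift by $N$ multiplies all these functions by the same bounded factor. We take their suprema and Hölder seminorms over $|x|\le N$. Their growth outside this interval is absorbed by the weights in Lemma 2.1.

Let $\kappa$ be small depending on $\beta$, and put
$$n_*=\lceil TN^2\rceil,\qquad\delta_n=\varepsilon^\beta L_n^{\beta-1/2},\qquad d_n=\varepsilon^{-3\kappa}\delta_n .$$
For $n\le n_*$ we have $\delta\lesssim\delta_n\le\varepsilon^\beta$ and $\delta_n^2L_n\lesssim1$. Define
$$\tau=\inf\Big\{n:\ [H_n]>d_n\ \text{ or }\ \max_{|x|\le N}|\log\tilde Y_n(x)|>\kappa\log N\Big\}.$$
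Since $[H_0]\lesssim\varepsilon^\beta$ and $\log Y_0$ is bounded, $\tau>0$.

### 5.1 The remainder

**Proposition 5.1.** *Let $\gamma'=2\beta\wedge\frac{1+\theta}2$. W.o.p., for all $n\le\tau\wedge n_*$,*
$$\|\mathcal R_n\|_\infty\le\varepsilon^{\gamma'-C\kappa},\qquad[\mathcal R_n]\le\delta_n .$$

*Proof.* Split the sum over $j$ into dyadic blocks. Consider one block $m\le j<n'$, with $n'\le2m+1$, and its contribution at time $n'$. Put
$$L=L_m,\qquad d=d_{\lfloor m/2\rfloor},\qquad S=\lfloor m/2\rfloor\wedge S_{Kd}.$$
Then $L_S^{-1}\lesssim L^{-1}+d^{7/5}$. In this proof $\preceq$ denotes an inequality up to a factor $\varepsilon^{-C\kappa}$, so that $d^2L\preceq1$. We claim that, w.o.p. on $\{n'\le\tau\}$, the contribution of the block is
$$\preceq d^2+d^{3+\theta}L .\tag{5.2}$$
The term $\mathfrak r$ gives $d^6L^2$, which satisfies this bound.

Let $\Omega_j\in\mathcal F_j$ be the event that $\tau>j-S$ and that the scheme restarted at time $j-S$ satisfies (3.4) up to time $j$. By Proposition 3.2, w.o.p. $\Omega_j$ occurs whenever $\tau>j-S$. It therefore suffices to estimate the sums of
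$$f_j=\mathbf 1_{\Omega_j}\tilde P^{n'-1-j}\big(\tilde Y_j(R-c)\big)(x),\qquad f_j'=\mathbf 1_{\Omega_j}\nabla\tilde P^{n'-1-j}(\tilde Y_jF)(x).$$

For $s\le S$, the conditions defining $\Omega_j$ up to time $j-s$ imply $[H_{j-s}]\le Kd$ and $\tilde Y_{j-s}\preceq1$. The later conditions fail with negligible probability. Proposition 3.3, applied at time $j-s$ with $Kd$ in place of $d$, gives
$$\|\mathbb E(f_j|\mathcal F_{j-s})\|_q\preceq d^3L_s^{-3/2}+d^{5+\theta},\qquad\|\mathbb E(f_j'|\mathcal F_{j-s})\|_q\preceq L_{n'-j}^{-1}(d^2L_s^{-1}+d^{3+\theta}).\tag{5.3}$$
By (3.5) we also have $\|f_j\|_q\preceq d^3(L_{n'-j}^{-1/2}+d^{1/5})$. Interpolating with weights $\frac23$ and $\frac13$ yields
$$\|\mathbb E(f_j|\mathcal F_{j-s})\|_q\preceq d^3L_s^{-1}(L_{n'-j}^{-1/6}+d^{1/15})+d^{5+\theta}.\tag{5.4}$$

Let $0=s_0<s_1<\dots<s_I=S$ consist of $0$, $S$ and the powers of two between them. Write
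$$f_j=\mathbb E(f_j|\mathcal F_{j-S})+\sum_{i<I}\big(\mathbb E(f_j|\mathcal F_{j-s_i})-\mathbb E(f_j|\mathcal F_{j-s_{i+1}})\big).$$
For fixed $i$, the summands are martingale differences along each residue class of $j$ modulo $s_{i+1}$. The inequalities of Burkholder and Cauchy–Schwarz give
$$\Big\|\sum_jf_j\Big\|_q\lesssim\sum_j\|\mathbb E(f_j|\mathcal F_{j-S})\|_q+\sum_{i<I}L_{s_i}\Big(\sum_j\|\mathbb E(f_j|\mathcal F_{j-s_i})\|_q^2\Big)^{1/2},$$
and likewise for $f'$. Inserting (5.3) and (5.4), we find
$$\Big\|\sum_jf_j\Big\|_q\preceq d^3L^{5/6}+d^{3+1/15}L+d^{5+\theta}L^2,\qquad\Big\|\sum_jf_j'\Big\|_q\preceq d^2+d^{3+\theta}L .$$
Since $d^3L^{5/6}\le d^2+d^{3+1/6}L$ and $d^2L\preceq1$, this proves (5.2).

Up to $\preceq$, each term in (5.2) is a power of $\varepsilon$ times a power of $L$. Evaluating at $L\asymp1$ and $L\asymp N$ shows that both are $\preceq\varepsilon^{\gamma'}$. There are $O(\log N)$ blocks, so the first assertion follows.

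For the seminorm, a block ending before $n/2$ gains a factor $L_n^{-1/2}$ from $\tilde P^{n-n'}$. Each of the boundedly many remaining blocks has supremum $\preceq\delta_n^{1+\theta}$, by (5.2). Thus
$$[\mathcal R_n]\preceq\varepsilon^{\gamma'}L_n^{-1/2}+\delta_n^{1+\theta}.$$
Because $\gamma'>\beta$, the second assertion follows for small $\kappa$. ∎

### 5.2 The martingale term

Let $\lfloor x\rceil$ be the integer nearest to $x$. For $z=(t,x)$, put $\hat Y(z)=\tilde Y_{\lfloor t\rfloor}(\lfloor x\rceil)\mathbf 1_{t<\tau}$.

For $z'=(s,y)$ with $s<t$, let $G(z,z')=G_{t-s}(y-x)$. Let $\tilde G(z,z')$ be the kernel of $\tilde P^{\lfloor t\rfloor-1-\lfloor s\rfloor}A$ at $(\lfloor x\rceil,\lfloor y\rceil)$ if $s<\lfloor t\rfloor$, and zero otherwise. For a kernel $k$ we write
$$(k\bullet f)(z)=\int_0^t\!\!\int_{\mathbb R}k(z,z')f(z')\,\xi(dz').$$
Put $\|f(t)\|_q=\sup_{|x|\le N}\|f(t,x)\|_q$. For the predictable integrands used below, Lemma 2.1 and Burkholder's inequality give
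$$\|(k\bullet f)(t)\|_q^2\lesssim\int_0^t\psi(t-s)\|f(s)\|_q^2\,ds .\tag{5.5}$$
Here $\psi(r)=r^{-1/2}$ for $k\in\{G,\tilde G\}$, and $\psi(r)=r^{-1/2}\wedge r^{-3/2}$ for $k=\tilde G-G$.

Finally, let $X_j=X_j^{(j)}$ and $\omega_s(y)=\xi([\lfloor s\rfloor,s]\times[y-\frac12,y+\frac12))$.

**Lemma 5.2.** *There are exponentially decaying sequences $\lambda_1,\lambda_2$, independent of $N$, such that the Gaussian field $\Theta_0(s,y)=(\lambda_1*X_{\lfloor s\rfloor}+\lambda_2*\omega_s)(\lfloor y\rceil)$ satisfies, for $n\le n_*$,*
$$\big\|\mathbf 1_{n\le\tau}\big(\mathcal M_n-\delta\,\tilde G\bullet(\hat Y(1+\delta\Theta_0))(n)\big)\big\|_q\lesssim\delta\,\varepsilon^{\beta/5-C\kappa}.$$

*Proof.* Fix $j<n\wedge\tau$ and let $k(y)=\tilde p_{n-1-j}(y-x)$. The first-order term is $\delta\sum_y\eta_j(y)A^*(k\tilde Y_j)(y)$. We replace $A^*(k\tilde Y_j)$ by
$$(A^*k)\,\tilde Y_j\,(1+A^*g_j-g_j),$$
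noting that $A^*g_j-g_j$ is a local linear form in $w_j$.

The polynomial $\mathfrak m_2$ consists of terms $\delta w(y)\eta(y')$ and centred terms $\delta^2\eta(y)\eta(y')$. By Itô's formula, the latter equal $\delta^2\int_j^{j+1}(\omega(y)\,d\omega(y')+\omega(y')\,d\omega(y))$. In each term, replace the prefactor $k\tilde Y_j$ by $(A^*k)\tilde Y_j$ evaluated at the site of the integrator. Discard $\mathfrak m_3,\mathfrak m_4,\mathfrak m_5$ and the factor $(1+c)^{-1}$. What remains has the form
$$\delta\sum_y(A^*k)(y)\tilde Y_j(y)\int_j^{j+1}\big(1+\lambda_1*w_j+\delta\lambda_2*\omega_s\big)(y)\,d\omega_s(y).$$

The errors made are martingale differences. By (2.1) and Burkholder's inequality, their norms are $O(\varepsilon^{-\kappa}\delta d_j(L_{n-j}^{-3/2}+d_jL_{n-j}^{-1/2}))$.

Next use (4.1) with $r=\lfloor j/2\rfloor\wedge\lfloor d_j^{-4/5}\rfloor$, together with $\|X_j-X_j^{(r)}\|_q\lesssim L_r^{-1/2}$. This gives
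$$\|\mathbf 1_{j<\tau}(w_j-\delta X_j)\|_q\lesssim d_j(L_j^{-1/2}+d_j^{1/5}).$$
After replacing $w_j$ by $\delta X_j$, the squared norm of the total error is at most a multiple of
$$\varepsilon^{-C\kappa}\delta^2\sum_{j<n}\delta_j^2L_{n-j}^{-1}\big(L_{n-j}^{-2}+L_j^{-1}+\delta_j^{2/5}\big)\lesssim\delta^2\varepsilon^{2\beta/5-C\kappa}.$$
Here we used $\delta_j\le\varepsilon^\beta$ and $\sum_{j<n}\delta_j^2L_{n-j}^{-1}\lesssim1$. ∎

## 6 Convergence of the scheme and of its error

We compare the mild equations for $\tilde Y$ and $Z$. In lattice units, $Z=\int G_t(y-x)Z(0,y)\,dy+\delta G\bullet Z$. Define
$$\mathcal E=\hat Y-Z\mathbf 1_{t<\tau},\qquad\mathcal I(t,x)=\tilde P^{\lfloor t\rfloor}Y_0(\lfloor x\rceil)-\int G_t(y-x)Z(0,y)\,dy .$$
For $t\le\tau\wedge n_*$,
$$\tilde Y_{\lfloor t\rfloor}(\lfloor x\rceil)-Z(t,x)=\mathcal I+\delta G\bullet\mathcal E+\delta(\tilde G-G)\bullet\hat Y+\delta^2\tilde G\bullet(\hat Y\Theta_0)+\mathcal R',\tag{6.1}$$
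where $\mathcal R'$ is the sum of the errors in Proposition 5.1 and Lemma 5.2.

### 6.1 The rate: proof of Theorem 1.2(i)

The oscillation of $\log Z(0)$ over a cell is $O(\varepsilon^\beta)$, and $W(\nabla H_0)=O(\varepsilon^{2\beta})$. Thus $Y_0$ is the cell average of $Z(0)$, up to a relative error $O(\varepsilon^{2\beta})$. Both kernels in $\mathcal I$ have mass one, so we may subtract $Z(0,x)$ from the data. Lemma 2.1 then gives
$$|\mathcal I(t,x)|\lesssim\varepsilon^{2\beta}+\varepsilon^\beta L_t^{\beta-1}.\tag{6.2}$$

We have $|\hat Y|\le\varepsilon^{-\kappa}$ on $|x|\le N$. In particular, the exceptional event of Proposition 5.1 contributes negligibly to the moments of $\mathcal E$. From (6.1) and (5.5),
$$\|\mathcal E(t)\|_q^2\lesssim\varepsilon^{2\beta}L_t^{2\beta-2}+\varepsilon^{2\gamma-C\kappa}+\delta^2\int_0^t(t-s)^{-1/2}\|\mathcal E(s)\|_q^2\,ds .$$
Since $\delta^2\sqrt{n_*}\lesssim1$, the singular Gronwall inequality yields
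$$\|\mathcal E(t)\|_q\lesssim\varepsilon^\beta L_t^{\beta-1}+\varepsilon^{\gamma-C\kappa}.\tag{6.3}$$

We now remove the stopping time. Insert (6.3) in (6.1). W.o.p., $|\tilde Y_n-Z(n)|\le\varepsilon^{\beta/2}$ at all grid points with $|x|\le N$ and $n\le\tau\wedge n_*$, including $n=\tau$. By Lemma 2.2, w.o.p. $\varepsilon^{\kappa}<\tilde Y_n<\varepsilon^{-\kappa}$ at these points.

Lemma 2.1 gives $[\tilde P^nY_0]\lesssim\delta_n$. As in Section 4.1, the increments of the stopped martingale have $L^q$ norm $O(\varepsilon^{-\kappa}\delta|x-x'|^{1/2})$. With Proposition 5.1, this shows that $[\tilde Y_n]\le\varepsilon^{-3\kappa/2}\delta_n$ w.o.p. One step of (3.1) gives $\|\nabla H_n\|_\infty\lesssim d_n$. Consequently
$$[H_n]\lesssim\varepsilon^{-5\kappa/2}\delta_n+d_n^2=o(d_n).$$
Neither condition in the definition of $\tau$ is met, so $\tau>n_*$ w.o.p.

Return to macroscopic units. Apply Markov's inequality to (6.3) on a net whose mesh is a large power of $\varepsilon$, and fill in the net using Lemma 2.2 and Kolmogorov's criterion. Take logarithms and use (5.1), where $W=O(d_n^2)$ and $\delta_n^2\le\varepsilon^{2\beta}$. Since $\kappa$ is arbitrarily small, we obtain (1.5).

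Summation by parts gives
$$\langle u^\varepsilon(t),\varphi_x^\lambda\rangle_\varepsilon-\langle u(t),\varphi_x^\lambda\rangle=-\int\big(h^\varepsilon(t,y+\tfrac\varepsilon2)-h(t,y)\big)(\varphi_x^\lambda)'(y)\,dy .$$
By Lemma 2.2 and the definition of $\tau$, w.o.p. both heights oscillate by at most $\varepsilon^{-C\kappa}\lambda^{1/2}|t|_\varepsilon^{\beta-1/2}$ on intervals of length $\lambda\ge\varepsilon$. Together with (1.5), this bounds the integral by
$$\varepsilon^{-C\kappa}|t|_\varepsilon^{\beta-1}\lambda^{-1}\min(\varepsilon^\gamma,\lambda^{1/2}).$$
Interpolation, with weight $2\alpha+2$ on $\lambda^{1/2}$, gives (1.6). ∎

### 6.2 The limiting error: proof of Theorem 1.2(ii)

Now $\beta>\frac14$, so $\gamma'>\frac12$.

*Step 1: a linear equation for the error.* We use lattice units, and $o(1)$ is meant in every $L^q$, uniformly in $t\le n_*$ and $|x|\le N$. By Section 6.1, $\hat Y=Z+o(1)$. Off a negligible event, $\mathcal R'=o(\delta)$.

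Let $\chi=(\tilde G-G)\bullet1$. We claim that
$$(\tilde G-G)\bullet\hat Y=Z\chi+o(1).$$
By (5.5), we may replace $\hat Y$ by $Z$ and discard the times $s<t-N$. On the remaining times, Lemmas 2.1 and 2.2 allow us to freeze the integrand at $Z((t-N)^+,x)$, at a cost $O(\varepsilon^{\beta/2})$. This value comes out of the integral, and it equals $Z(t,x)+o(1)$. Restoring the earlier times in $\chi$ proves the claim.

Also, (5.5) and (6.2) give
$$\delta\tilde G\bullet(\hat Y\Theta_0)=\delta G\bullet(Z\Theta_0)+o(1),\qquad\|G\bullet\mathcal I\|_q^2\lesssim\varepsilon^{4\beta-1}+\varepsilon^{2\beta}\to0 .$$
Put $\Theta=\chi+\Theta_0$, and let $V^\varepsilon$ solve
$$V^\varepsilon=\delta G\bullet(V^\varepsilon+Z\Theta).\tag{6.4}$$
By (6.1), the field $\delta^{-1}(\mathcal E-\mathcal I)-Z\chi$ solves (6.4) up to $o(1)$. By Gronwall's inequality it equals $V^\varepsilon+o(1)$.

At a fixed positive macroscopic time, $\mathcal I=o(\delta)$. At such a time, w.o.p., both $W$ and $(\mathcal E/Z)^2$ are $O(\varepsilon^{1-C\kappa})$. Taking logarithms and recalling that $\nu\delta=\varepsilon^{1/2}$, we obtain, off a negligible event,
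$$\varepsilon^{-1/2}e^\varepsilon=\chi+V^\varepsilon/Z+o(1).\tag{6.5}$$

*Step 2: averaging of $\Theta$.* The field $\Theta$ is centred, Gaussian and predictable. Its kernel with respect to $\xi$ is invariant under simultaneous integer translations. With $r=t-s$, this kernel is bounded by a multiple of
$$L_r^{-2}e^{-c_0|x-y|/L_r}+\mathbf 1_{r\le2}\,r^{-1/2}e^{-|x-y|/\sqrt r}$$
for some $c_0>0$. As $\varepsilon\to0$ it converges pointwise to a kernel $\vartheta$, obtained by replacing $\tilde P$ by $P$ and removing the drift from $G$.

Time lags above $r_0$ contribute $O(r_0^{-1/2})$ to the variance, and at bounded lags periodisation is negligible. At positive macroscopic times we therefore have
$$\mathbb E\Theta(z)^2-\int\vartheta(z,z')^2dz'\to0 .$$
For the same reason, the covariances of $\Theta$, and those of $\chi$, tend to zero between macroscopically distinct points of $\mathbb R_+\times\mathbb T$.

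Let $\sigma_0^2=\int_{[0,1]^2}\int\vartheta(z,z')^2dz'dz$. For Gaussian fields, $\operatorname{Cov}(\Theta(z)^2,\Theta(z')^2)=2\operatorname{Cov}(\Theta(z),\Theta(z'))^2$. Hence, in macroscopic units and for bounded $f$ and $\varphi$,
$$\iint f\Theta\to0,\qquad\iint f\Theta^2\to\sigma_0^2\iint f,\qquad\int\varphi\,\chi(t)\to0\qquad\text{in }L^2(\Omega).\tag{6.6}$$

To bound $\sigma_0$ from below, let a bar denote averaging over spatial cells. The field $\Theta+G\bullet1$ is constant on each such cell. In lattice units, the limiting variance of the increment of $G\bullet1$ between $x$ and $y$ is
$$\int_{\mathbb R}\frac{2(1-\cos k(x-y))}{2\nu k^2}\frac{dk}{2\pi}=\frac{|x-y|}{2\nu}.$$
The limiting mean square of $\Theta-\bar\Theta$ is therefore
$$\frac12\int_0^1\!\!\int_0^1\frac{|x-y|}{2\nu}\,dx\,dy=\frac1{12\nu}.\tag{6.7}$$
Thus $\sigma=\sigma_0/\nu\ge(12\nu^3)^{-1/2}$.

*Step 3: passage to the limit.* We use macroscopic units from now on. For bounded $f$, consider the continuous martingales $\int_0^t\!\int f\xi$ and $\int_0^t\!\int f\Theta\xi$. By (6.6), their brackets converge to those of $\xi$ and $\sigma_0\tilde\xi$. The martingale central limit theorem gives $(\xi,\Theta\xi)\to(\xi,\sigma_0\tilde\xi)$ in finite-dimensional law. The convergence is joint with $Z$, which is a fixed measurable function of $\xi$.

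Equation (6.4) is (1.4) with $\nu^{-1}\Theta\xi$ in place of $\tilde\xi$. Since $\Theta$ is bounded in every $L^q$, its Picard iteration converges in $L^q$ uniformly in $\varepsilon$, and the iterates are equicontinuous in $L^q$. Each iterate can thus be approximated, uniformly in $\varepsilon$, by replacing kernels and integrands with adapted step functions. The result is a polynomial in finitely many values of $Z$ and finitely many increments of $\xi$ and $\Theta\xi$. It follows that $V^\varepsilon\to\sigma V$ in finite-dimensional law, jointly with $Z$.

Equicontinuity, (6.5) and (6.6) now give convergence of $\varepsilon^{-1/2}e^\varepsilon(t)$ to $\sigma\Psi(t)$ against any finite family of test functions, jointly with $h(t)$. By (6.5), its $L^q(\mathbb T)$ norm is bounded in probability. For $q>1/\kappa$, the embedding $L^q(\mathbb T)\subset\mathcal C^{-\kappa}(\mathbb T)$ is compact. This gives tightness and completes the proof. ∎

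### 6.3 The lower bound: proof of Theorem 1.2(iii)

We first show that $\mathcal X=\int_0^1\varphi\Psi(t)$ has no atom at zero. Since (1.4) is linear in $\tilde\xi$, the variable $\mathcal X$ is a centred Gaussian conditionally on $\xi$.

Let $f_r=r^{-1}\mathbf 1_{[t-r,t]}\varphi$. The field $\mathbb E[V\tilde\xi(f_r)\mid\xi]$ solves (1.4) with $f_r$ in place of $\tilde\xi$. It vanishes before time $t-r$ and is bounded in $L^q$. By its mild equation, its value at time $t$ tends to $Z(t)\varphi$ as $r\to0$. Hence
$$\mathbb E[\mathcal X\tilde\xi(f_r)\mid\xi]\to\int_0^1\varphi^2>0\quad\text{in probability}.$$
The conditional variance of $\mathcal X$ is therefore almost surely positive.

Now take an independent white noise $\xi''$ and put $\xi'=\bar\xi+\xi''-\bar\xi''$. Given $\mathcal G_\varepsilon$, the white noises $\xi$ and $\xi'$ are independent and identically distributed, and they produce the same $h^\varepsilon$. Primes will denote objects built from $\xi'$. In the joint filtration, the cross-bracket of $\int f\xi$ and $\int f'\xi'$ is $\iint\bar f\,\bar f'$.

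As in (6.6), the product $\bar\Theta\bar\Theta'$ averages to a constant $\sigma_\times$. By Cauchy–Schwarz and (6.7),
$$\sigma_\times\le\sigma_0^2-\frac1{12\nu}.$$
The martingale central limit theorem shows that $(\xi,\xi',\Theta\xi,\Theta'\xi')$ converges to $(\xi,\xi,\tilde\xi_1,\tilde\xi_2)$. Here $\tilde\xi_1,\tilde\xi_2$ are jointly Gaussian white noises independent of $\xi$, with variances $\sigma_0^2$ and covariance $\sigma_\times$. Moreover $Z-Z'\to0$, by (i).

Apply (6.5) and Step 3 to both noises and subtract. We obtain
$$\varepsilon^{-1/2}\int_0^1\varphi\,(h'-h)(t)\ \longrightarrow\ \sigma'\mathcal X\quad\text{in law},\qquad\sigma'=\nu^{-1}\sqrt{2(\sigma_0^2-\sigma_\times)}>0 .$$
By Jensen's inequality and conditional independence,
$$\mathbb P\Big(\Big|\mathcal A_\varepsilon-\int_0^1\varphi h(t)\Big|\le r\varepsilon^{1/2}\Big)^2\le\mathbb P\Big(\Big|\int_0^1\varphi\,(h'-h)(t)\Big|\le2r\varepsilon^{1/2}\Big).$$
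The upper limit of the right side is at most $\mathbb P(\sigma'|\mathcal X|\le2r)$, which tends to zero with $r$. ∎

## Appendix A: Basic estimates for the heat equations

*Proof of Lemma 2.1.* The function $\hat p$ is real on the real axis, so $|\hat p(k+i\varsigma)|^2\le\hat p(k)^2+C\varsigma^2$ for bounded real $\varsigma$. The perturbation $\varepsilon\hat p'$ is $O(\varepsilon(|k|+|\varsigma|))$. By Assumption 1.1, for $|k|\le\pi$,
$$|\hat{\tilde p}(k+i\varsigma)|\le\exp\big(-c_0k^2+C(\varsigma^2+\varepsilon^2)\big).$$
In the Fourier inversion formula, shift the contour to $\varsigma=\pm\lambda/L_s$. Each gradient contributes a factor $O(|k|+L_s^{-1})$, which proves the first bound.

For $z=k+i\varsigma$, we have $|\hat{\tilde p}(z)-e^{i\varepsilon C_\star z-\nu z^2}|\lesssim(|z|+\varepsilon)^3$. On the shifted contour, the $s$-th powers thus differ by $O(s(|k|+L_s^{-1})^3e^{-c_0sk^2})$. The integral of this bound is $O(L_s^{-2})$, as is the Gaussian integral over $|k|>\pi$. ∎

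*Proof of Lemma 2.2.* Multiplication by a deterministic exponential and a Galilean change of variables reduce (1.1) to the periodic equation without drift. The positive moments and the increment bounds follow from the mild formulation, Burkholder's inequality and Kolmogorov's criterion [W].

For negative moments we use Mueller's argument and his comparison principle, which states that ordered initial data give ordered solutions [Mu]. Let $T_i$ be the first time at which $\inf_xZ\le2^{-i}\inf Z(0)$. By the increment bounds, the solution started from $1$ reaches $\frac12$ before time $r$ with probability at most $Cr$. Comparison, linearity and the strong Markov property then give
$$\mathbb P(T_{i+1}-T_i\le r\mid\mathcal F_{T_i})\le Cr .$$
If $T_{2i}\le T$, at least $i$ of the first $2i$ gaps are at most $T/i$. Hence $\mathbb P(T_{2i}\le T)\le(4CT/i)^i$, which gives all negative moments. ∎

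## References

[AC] A. Adhikari, S. Chatterjee. An invariance principle for the 1D KPZ equation. arXiv:2208.02492.

[BG] L. Bertini, G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. *Comm. Math. Phys.* 183 (1997).

[BN] Y. Bruned, U. Nadeem. Convergence of space-discretised gKPZ via regularity structures. arXiv:2207.09946.

[CM] G. Cannizzaro, K. Matetski. Space-time discrete KPZ equation. arXiv:1611.09719.

[DG] A. M. Davie, J. G. Gaines. Convergence of numerical schemes for the solution of parabolic stochastic partial differential equations. *Math. Comp.* 70 (2001).

[DT] A. Dembo, L.-C. Tsai. Weakly asymmetric non-simple exclusion process and the Kardar–Parisi–Zhang equation. *Comm. Math. Phys.* 341 (2016).

[EH] D. Erhard, M. Hairer. Discretisation of regularity structures. arXiv:1705.02836.

[GHS] M. Gerencsér, Y.-S. Hsu, R. Steele. The sharp rate of probabilistically strong convergence to the KPZ equation. arXiv:2609.02755.

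[GJ] P. Gonçalves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. *Arch. Ration. Mech. Anal.* 212 (2014).

[GP] M. Gubinelli, N. Perkowski. KPZ reloaded. arXiv:1508.03877.

[HM] M. Hairer, K. Matetski. Optimal rate of convergence for stochastic Burgers-type equations. arXiv:1504.05134.

[JM] M. Jara, G. R. Moreno Flores. Scaling of the Sasamoto–Spohn model in equilibrium. arXiv:1810.09875.

[KP] T. G. Kurtz, P. Protter. Wong–Zakai corrections, random evolutions, and simulation schemes for SDEs. In *Stochastic Analysis*, Academic Press (1991).

[L] K. Lê. A stochastic sewing lemma and applications. *Electron. J. Probab.* 25 (2020).

[Mu] C. Mueller. On the support of solutions to the heat equation with noise. *Stochastics Stochastics Rep.* 37 (1991).

[MY] T. Müller-Gronbach, L. Yaroslavtseva. Sharp lower error bounds for strong approximation of SDEs with discontinuous drift coefficient by coupling of noise. *Ann. Appl. Probab.* 33 (2023).

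[Sh] J. Shatah. Normal forms and quadratic nonlinear Klein–Gordon equations. *Comm. Pure Appl. Math.* 38 (1985).

[W] J. B. Walsh. An introduction to stochastic partial differential equations. *Lecture Notes in Math.* 1180 (1986).

[Y] K. Yang. Time-inhomogeneous KPZ equation from non-equilibrium Ginzburg–Landau SDEs. arXiv:2303.01499.
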